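\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{iTheorem}{Theorem}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\B{\mathcal B}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\cN{\mathcal N}
\def\gl{\mathfrak{gl}}
\def\fsl{\mathfrak{sl}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\df{\operatorname{def}}
\def\grmod{\operatorname{grmod-}\!}
\def\tT{\widetilde T}
\def\la{\lambda}
\def\La{\Lambda}

\title{The Koszul dual of super category $\mathcal O$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brundan, Losev and Webster proved that the integral blocks of parabolic category $\cO$ for $\gl_{n|m}(\C)$ are Koszul, and asked what their Koszul duals are. We show that the dual is a block of parabolic category $\cO$ for the Lie algebra $\gl_\infty$. We also present it by generators and relations, as a tensor product algebra with infinitely many red strands. From this we obtain an equivalence of bounded derived categories, determine how much of the skew Howe dual categorical action persists, and show that $\Ext^*$ between two irreducibles of atypicality $r$ is free of finite rank over a polynomial ring in $r$ variables.
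\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this article is to extend parabolic-singular duality to the general linear Lie superalgebra. For a semisimple Lie algebra, the theorem of Beilinson, Ginzburg and Soergel \cite{BGS} and Backelin \cite{Ba} has two halves. Each integral block of parabolic category $\cO$ is Koszul, and its Koszul dual is another such block, in which the parabolic and the singularity have changed places. For $\gl_{n|m}(\C)$, the first half is the main theorem of Brundan, Losev and Webster \cite{BLW}. They left the second half as a question \cite[Remark 5.28]{BLW}: can the Koszul dual be described, and to what extent is it governed by skew Howe duality, as it is for $\gl_n(\C)$?

Let $\B$ be an integral block of parabolic category $\cO$ for $\gl_{n|m}(\C)$, for any choice of Borel subalgebra. Suppose that the Levi subalgebra has $l$ factors, of which $k$ act on the odd part of the natural module. The irreducible objects $L(\la)$ of $\B$ are indexed by $01$-matrices $\la$ with rows $1,\dots,l$ and columns $j\in\Z$. Their column sums $k_j$ depend only on $\B$, and $k_j=k$ for almost all $j$. The Koszul dual of $\B$ is the Yoneda algebra
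\[
Y:=\bigoplus_{\la,\mu}\Ext^*_\B(L(\mu),L(\la)).
\]
To describe it, list the heights of the entries $1$ of $\la$, one column after another. This doubly infinite sequence is the $\rho$-shift of a weight $\la^\dagger$ of $\gl_\infty$, dominant for the Levi subalgebra $\bigoplus_j\gl_{k_j}$. Let $\cO^\dagger$ be the block of parabolic category $\cO$ for $\gl_\infty$ with these highest weights; see Definition~\ref{odagger}.

\begin{iTheorem}\label{A}
The block $\cO^\dagger$ is Koszul dual to $\B$, in the following sense.
\begin{itemize}
\item[(i)] The category $\cO^\dagger$ is equivalent to the category of bounded, locally finite dimensional $Y$-modules.
\item[(ii)] The bounded derived category of the graded lift of $\B$ is equivalent to that of finitely generated graded $Y$-modules. The equivalence takes irreducibles to indecomposable projectives, indecomposable injectives to irreducible $\gl_\infty$-modules, and dual parabolic Verma supermodules to parabolic Verma modules.
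\end{itemize}
\end{iTheorem}

Our second description is by generators and relations. Webster \cite{W} categorified finite tensor products by algebras of diagrams with red and black strands. In Definition~\ref{tdef} we introduce such an algebra $T$ for $\fsl_l$ with one red strand, labelled $k_j$, for every $j\in\Z$. It has finitely many black strands, and the number of these labelled $k$ is the atypicality of $\B$.

\begin{iTheorem}\label{B}
The Yoneda algebra $Y$ is graded Morita equivalent to $T$.
\end{iTheorem}

The presentation has two further consequences. The first concerns the supermodules themselves. The second addresses the remaining part of the question from \cite{BLW}.

\begin{iTheorem}\label{C}
\begin{itemize}
\item[(i)] If $\B$ has atypicality $r$, then a polynomial ring $\C[z_1,\dots,z_r]$ with $\deg z_a=2a$ acts centrally on $Y$, and every $\Ext^*_\B(L(\mu),L(\la))$ is free of finite rank over it.
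\item[(ii)] Fix $l$, $k$ and the column sums, and let the sizes of the Levi factors vary. The sum of the resulting Koszul duals carries a categorical action of $\fsl_k\oplus\fsl_{l-k}$. It carries no integrable categorical $\fsl_l$-action with the same weight decomposition.
\end{itemize}
\end{iTheorem}

Integrality is not a real restriction. The equivalences of \cite{CMW} sort the entries of a $\rho$-shifted weight by their classes modulo $\Z$. They therefore identify any parabolic block with an outer tensor product of integral ones.

Here is the idea of the proofs. By \cite{BLW}, each large finite interval $J$ of columns gives a subquotient of $\B$ equivalent to a classical block, and classical duality describes its Yoneda algebra $Y_J$. We show that $Y$, $\cO^\dagger$ and $T$ are all approximated by the algebras $Y_J$. The classical isomorphisms come with no compatibility as $J$ varies. However they form torsors for algebraic groups, and this allows us to choose them compatibly. The finiteness statements in Theorems~\ref{A}(ii) and \ref{C} are then proved with diagrams.

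To our knowledge, the dual of an atypical block was previously known only in small cases. For instance, finite dimensional blocks of atypicality one give the preprojective algebra of the doubly infinite line; see \cite[Appendix B]{H}. Finite generation of cohomology and growth of Ext groups in super category $\cO$ are studied in \cite{CS,LNW,Z}. Category $\cO$ for $\gl_\infty$ was studied through finite rank subquotients by Coulembier and Penkov \cite{CP}, and we use the same truncation technique. The algebra $T$ has a cyclotomic relation at every node but one, like the algebras used in \cite{NV,LNV} to categorify parabolic Verma modules. One feature of the classical theory is not established here: we do not identify the functors of Theorem~\ref{C}(ii) with derived Zuckerman functors, as \cite{MOS} would suggest.

Section~\ref{s2} treats the subquotients of $\B$. Theorem~\ref{A}(i) is proved in Section~\ref{s3}, Theorem~\ref{B} in Section~\ref{s4}, and the remaining statements in Section~\ref{s5}.

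\vspace{2mm}
\noindent
{\em Conventions.}
We work over $\C$. Algebras are locally unital, and modules over them are locally unital right modules. If an algebra $A$ has distinguished idempotents $1_\la$, we put $1_\Sigma A1_\Sigma:=\bigoplus_{\la,\mu\in\Sigma}1_\la A1_\mu$ and call this a {\em corner} of $A$. We write $\langle X\rangle$ for the two-sided ideal generated by $\{1_\nu\mid\nu\in X\}$. The shift $\langle 1\rangle$ raises degrees by one.

\section{Blocks and their subquotients}\label{s2}

In this section we recall what we need from \cite{BLW}, and relate $Y$ to the Yoneda algebras of classical blocks.

\subsection{Super parabolic category $\cO$}
Fix $n_1,\dots,n_l\in\N$ and $c_1,\dots,c_l\in\{0,1\}$, and set $k:=\sum_ic_i$. We assume that $0<k<l$, the other cases being classical. Let $U_i$ be a space of dimension $n_i$ and parity $c_i$. Let $\mathfrak p\subseteq\gl(U_1\oplus\dots\oplus U_l)$ be the block upper triangular subalgebra. We consider the category of finitely generated supermodules with integral weight space decomposition that are locally finite over $\mathfrak p$, with the parity convention of \cite[Definition 3.1]{BLW}.

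Its irreducibles are indexed by the $01$-matrices $\la=(\la_{ij})_{1\le i\le l,\,j\in\Z}$ having exactly $n_i$ entries different from $c_i$ in row $i$. The positions of these entries are the coordinates of the $\rho$-shifted highest weight on $U_i$. By \cite[Theorems 2.22 and 3.10]{BLW}, the blocks are given by fixing the column sums $(k_j)_{j\in\Z}$. Fix a block $\B$, with set of matrices $\La$. It is a highest weight category with duality for the order
\[
\la\le\mu\quad\Longleftrightarrow\quad\sum_{i\le a,\ j\le b}(\la_{ij}-\mu_{ij})\ge0\quad\text{for all }a,b.
\]
We use the usual notation $L(\la),\Delta(\la),\nabla(\la),P(\la),I(\la)$. All of these objects have finite length. If column $j$ of $\la$ has $a_j$ ones in rows with $c_i=0$ and $b_j$ zeros in rows with $c_i=1$, the {\em atypicality} of $\B$ is $r=\sum_j\min(a_j,b_j)$.

Let $A:=\bigoplus_{\la,\mu}\Hom(P(\mu),P(\la))$. By \cite[Theorems 5.11 and 5.26]{BLW}, $A$ has a grading which is standard Koszul, meaning that standard modules have linear projective resolutions, and hence Koszul. We write $\B^{\mathrm{gr}}$ for the category of finite dimensional graded $A$-modules. In the Yoneda algebra we have $1_\la Y1_\mu=\Ext^*(L(\mu),L(\la))$. Each graded piece of $Y1_\mu$ is finite dimensional, because projectives have finite length.

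By the PBW theorem, local finiteness over $\mathfrak p$ is equivalent to local finiteness over $\mathfrak p_{\bar0}$. So shuffling the even $U_i$ past the odd ones changes the labelling and the order, but changes neither $\B$ nor $Y$.

\subsection{Yoneda algebras of subquotients}
Let $\Sigma\subset\La$ be finite and convex. Let $\Sigma^\downarrow$ and $\Sigma^\uparrow$ be the ideal and the coideal that it generates. Choose an ideal $\Gamma$ of $\La$ containing $\Sigma$ as a coideal. The smallest choice is $\Sigma^\downarrow$, and the largest is $\Sigma\cup(\La\setminus\Sigma^\uparrow)$. Put
\[
A^\Gamma:=A/\langle\La\setminus\Gamma\rangle,\qquad A_\Sigma:=1_\Sigma A^\Gamma1_\Sigma .
\]
For $\la\in\Sigma$, the module $1_\la A^\Gamma$ is obtained from a $\Delta$-flag of $P(\la)$ by discarding the sections $\Delta(\nu)$ with $\nu\notin\Sigma$. Hence $A_\Sigma$ does not depend on $\Gamma$. Let $Y_\Sigma$ be its Yoneda algebra. This is finite dimensional, since $A_\Sigma$ is quasi-hereditary.

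\begin{Lemma}\label{sub}
Suppose that $\Sigma^\downarrow\setminus\Sigma\subseteq X\subseteq\La\setminus\Sigma^\uparrow$. Then the ideal $1_\Sigma\langle X\rangle1_\Sigma$ of $1_\Sigma Y1_\Sigma$ is independent of $X$. The quotient by it is isomorphic to $Y_\Sigma$, compatibly with the gradings and the idempotents $1_\la$.
\end{Lemma}

\begin{proof}
Take $\Gamma$ as above. Passing from $A$ to $A^\Gamma$ preserves all Ext groups between $A^\Gamma$-modules. Passing on to $A_\Sigma$ preserves $\Ext^*(\Delta(\la),-)$ for $\la\in\Sigma$; see \cite[\S2.5]{BLW}. So $A^\Gamma$ is Koszul with Yoneda algebra $1_\Gamma Y1_\Gamma$. Also $A_\Sigma$ is standard Koszul with a duality, hence Koszul by \cite[Theorem 1]{ADL}.

Let $V$ be the degree one part of $A^\Gamma$, and let $R\subseteq V\otimes V$ be its space of quadratic relations. Then $A_\Sigma$ is the quadratic algebra with generators $V_\Sigma:=1_\Sigma V1_\Sigma$ and relations $R\cap(V_\Sigma\otimes V_\Sigma)$. The annihilator of this intersection is the restriction of $R^\perp$ to $V_\Sigma\otimes V_\Sigma$. Thus the quadratic dual of $A_\Sigma$ is the quotient of that of $A^\Gamma$ by $\langle\Gamma\setminus\Sigma\rangle$. The Yoneda algebra of a Koszul algebra is opposite to its quadratic dual \cite[Theorem 2.10.1]{BGS}, so we have the required isomorphism for $X=\Gamma\setminus\Sigma$.

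Apply this to the smallest and the largest $\Gamma$. We get two nested ideals of the same finite codimension, so they are equal. The ideal defined by any $X$ as in the lemma lies between them.
\end{proof}

\subsection{Classical duality}\label{classical}
For a finite interval $J\subset\Z$, let $\La_J$ be the set of $\la\in\La$ whose columns outside $J$ all equal $(c_1,\dots,c_l)$. This set is finite and convex \cite[\S2.8]{BLW}. Call $J$ {\em admissible} if $\La_J\neq\varnothing$ and $|J|\ge2\max(1,n_1,\dots,n_l)$. We abbreviate $A_J:=A_{\La_J}$ and $Y_J:=Y_{\La_J}$.

\begin{Corollary}\label{approxY}
Let $\Sigma\subset\La$ be finite and $d\in\N$. For all large $J$, the map $1_\Sigma Y1_\Sigma\to1_\Sigma Y_J1_\Sigma$ is bijective in degrees $\le d$.
\end{Corollary}

\begin{proof}
Take $J$ so that $\La_J$ contains the finitely many $\nu$ for which $1_\nu Y1_\Sigma$ is non-zero in some degree $\le d$. Then apply Lemma~\ref{sub} to $\La_J$.
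\end{proof}

For $\la\in\La$ and $j\in\Z$, let
\[
\la^j:=\{l+1-i\mid\la_{ij}=1\}\subseteq\{1,\dots,l\}.
\]
Let $J$ be admissible and $N:=\sum_{j\in J}k_j$. For $\la\in\La_J$, write each $\la^j$ in decreasing order and concatenate in increasing order of $j\in J$. The results are the $\rho$-shifted highest weights in a block $\cO_J^\dagger$ of parabolic category $\cO$ for $\gl_N$, with Levi subalgebra $\bigoplus_{j\in J}\gl_{k_j}$. On matrices this relabelling is a quarter turn, so the Bruhat order of $\cO_J^\dagger$ is {\em opposite} to $\le$. Let $A_J^\dagger$ be the basic algebra of $\cO_J^\dagger$, with idempotents $1_\la$ for $\la\in\La_J$.

Let $\kappa$ be the transpose of the partition formed by the row sums of $(\la_{ij})_{j\in J}$. The {\em defect}
\[
\df(\B):=\tfrac12\Big(\sum_t\kappa_t^2-\sum_{j\in J}k_j^2\Big)
\]
is independent of the admissible interval $J$, by \cite[Lemma 2.2]{BLW}. The following statement combines known results.

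\begin{Theorem}\label{finite}
For admissible $J$ there is an isomorphism $Y_J\cong A_J^\dagger$ preserving each $1_\la$. These algebras have global dimension $2\df(\B)$.
\end{Theorem}

\begin{proof}
By \cite[Theorems 2.12, 2.19 and 3.10]{BLW}, $A_J$ is the basic algebra of a block of parabolic category $\cO$ for $\gl_N$. There the $\rho$-shifted weight labelled by $\la$ lists, row by row, the positions $j\in J$ of the ones. By \cite{BGS,Ba}, its Yoneda algebra is the basic algebra of the block with parabolic and singularity exchanged, the labels being matched by $w\mapsto w^{-1}w_0$. This labelled form is stated in \cite[\S2.5]{CM}. On matrices, $w\mapsto w^{-1}w_0$ is a quarter turn. The two directions of turning differ by the diagram automorphism of $\gl_N$, so we get the first assertion.

By \cite{CM}, an integral block has global dimension $2\mathbf a(w_0w')-2\mathbf a(w'')$. Here $\mathbf a$ is Lusztig's function, and $w'$ and $w''$ are the longest elements of the singular and the parabolic Weyl groups. For $\cO_J^\dagger$ this equals $2\sum_t\binom{\kappa_t}2-2\sum_{j\in J}\binom{k_j}2=2\df(\B)$.
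\end{proof}

\subsection{Gluing isomorphisms}
In the next lemma all algebras have finitely many labelled orthogonal idempotents, and possibly a grading. All maps are required to respect these data.

\begin{Lemma}\label{glue}
Let $(R_t)_{t\ge1}$ and $(S_t)_{t\ge1}$ be finite dimensional algebras with $R_t\cong S_t$ for every $t$. Suppose that $R_t$ and $S_t$ are given as quotients of corresponding corners of $R_{t+1}$ and $S_{t+1}$, and that every isomorphism $R_{t+1}\to S_{t+1}$ matches the two kernels. Then there are isomorphisms $\phi_t:R_t\to S_t$ such that $\phi_{t+1}$ induces $\phi_t$ for all $t$.
\end{Lemma}

\begin{proof}
The set $X_t$ of isomorphisms $R_t\to S_t$ is a torsor for the linear algebraic group $G_t:=\operatorname{Aut}(R_t)$. The hypothesis gives compatible maps $X_{t+1}\to X_t$ and homomorphisms of algebraic groups $G_{t+1}\to G_t$. For $u\ge t$, the image of $X_u$ in $X_t$ is an orbit of the image of $G_u$, which is a closed subgroup of $G_t$. A descending chain of closed subgroups stabilizes, so these orbits stabilize too. The stable images are non-empty and surject onto one another. Hence $\varprojlim X_t\ne\varnothing$.
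\end{proof}

\section{The Lie algebra $\gl_\infty$}\label{s3}

The goal of this section is Theorem~\ref{A}(i). The parities $c_i$ may come in any order.

\subsection{The dual block}
Let $\gl_\infty$ be the Lie algebra of $\Z\times\Z$ matrices with finitely many non-zero entries, and let $\mathfrak b$ be its upper triangular subalgebra. Weights are arbitrary sequences indexed by $\Z$. Put $\rho:=(-p)_{p\in\Z}$, and write $\omega\preceq\omega'$ if $\omega'-\omega$ is a finite sum of positive roots.

Cut $\Z$ into consecutive segments of lengths $k_j$, and let $\mathfrak m=\bigoplus_j\gl_{k_j}$ be the corresponding Levi subalgebra. For $\la\in\La$, define $\la^\dagger$ by requiring that $\la^\dagger+\rho$ lists $\la^j$ in decreasing order on the $j$th segment. Let $L(\la^\dagger)$ be the irreducible module of highest weight $\la^\dagger$. The {\em parabolic Verma module} $M(\la^\dagger)$ is induced from the irreducible $(\mathfrak m+\mathfrak b)$-module of highest weight $\la^\dagger$.

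\begin{Definition}\rm\label{odagger}
A set of weights is {\em bounded} if there is a finite set $\Sigma\subset\La$ such that each of its elements is $\preceq\la^\dagger$ for some $\la\in\Sigma$. Let $\cO^\dagger$ be the category of weight modules over $\gl_\infty$ such that
\begin{itemize}
\item[(O1)] the root vectors of $\mathfrak m$ act locally nilpotently;
\item[(O2)] every irreducible subquotient is some $L(\la^\dagger)$ with $\la\in\La$;
\item[(O3)] the set of weights is bounded and the weight spaces are finite dimensional.
\end{itemize}
A $Y$-module $X$ is {\em bounded} if $\{\nu^\dagger\mid X1_\nu\ne0\}$ is bounded. It is {\em locally finite dimensional} if each $X1_\nu$ is finite dimensional.
\end{Definition}

\begin{Theorem}\label{main1}
The category $\cO^\dagger$ is equivalent to the category of bounded, locally finite dimensional $Y$-modules. The equivalence takes $L(\la^\dagger)$ to the one dimensional module supported at $\la$. It takes $M(\la^\dagger)$ to the largest quotient of $1_\la Y$ supported on $\{\mu\mid\mu\ge\la\}$.
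\end{Theorem}

In particular the modules of finite length in $\cO^\dagger$ correspond to the finite dimensional $Y$-modules. So, up to equivalence, they form a category that does not depend on how the parities $c_i$ are shuffled.

\subsection{Truncated projectives}\label{trunc}
Let $J$ be admissible, and put
\[
\Gamma_J:=\{\nu\in\La\mid\nu^\dagger\preceq\la^\dagger\text{ for some }\la\in\La_J\}.
\]
Since $\la\le\mu$ implies $\mu^\dagger\preceq\la^\dagger$, this is a coideal of $\La$. Let $\mathfrak s_J\cong\gl_N$ be the subalgebra supported on the segments $j\in J$. The weights $\la^\dagger$ with $\la\in\La_J$ lie in one coset $C_J$ of the root lattice of $\mathfrak s_J$, and no other $\la^\dagger$ lies in $C_J$. A weight lying between two elements of $C_J$ belongs to $C_J$. Therefore $\La_J$ is an ideal of $\Gamma_J$.

Let $\cN_J$ be the category of weight modules satisfying (O1) and (O2) in which each weight is $\preceq\la^\dagger$ for some $\la\in\La_J$. It is closed under subquotients and direct sums. For $M\in\cN_J$, let $\operatorname{res}_JM$ be the sum of the weight spaces of $M$ with weights in $C_J$. This is an exact functor to weight $\mathfrak s_J$-modules that are locally finite over $\mathfrak s_J\cap(\mathfrak m+\mathfrak b)$. All positive root vectors outside $\mathfrak s_J$ kill $\operatorname{res}_JM$. It follows from the PBW theorem that $\operatorname{res}_JL(\nu^\dagger)$ is the irreducible object of $\cO_J^\dagger$ labelled $\nu$ if $\nu\in\La_J$. It is zero if $\nu\in\Gamma_J\setminus\La_J$.

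All weights in $C_J$ restrict to the same dominant weight of $\bigoplus_{j\notin J}\gl_{k_j}$. Let $V$ be the irreducible module with this highest weight. For $X\in\cO_J^\dagger$, let $\operatorname{ind}_JX$ be the module induced from the $(\mathfrak s_J+\mathfrak m+\mathfrak b)$-module $X\boxtimes V$. This functor is exact and takes parabolic Verma modules to parabolic Verma modules.

Any irreducible subquotient of $M(\la^\dagger)$ is detected in the parabolic Verma module for $\mathfrak s_{J'}$ when $J'$ is large. So it is $L(\mu^\dagger)$ for some $\mu\ge\la$, and hence $\operatorname{ind}_J$ takes values in $\cN_J$. By (O1), each non-zero vector of $\operatorname{res}_JM$ generates a copy of $V$. This gives
\[
\Hom(\operatorname{ind}_JX,M)\cong\Hom_{\mathfrak s_J}(X,\operatorname{res}_JM),\qquad\operatorname{res}_J\operatorname{ind}_JX\cong X .
\]
For $\la\in\La_J$, let $Q_J(\la)$ be the image under $\operatorname{ind}_J$ of the indecomposable projective of $\cO_J^\dagger$ labelled $\la$. By the last display, $Q_J(\la)$ is a finitely generated projective cover of $L(\la^\dagger)$ in $\cN_J$, and $\bigoplus_{\la\in\La_J}Q_J(\la)$ has endomorphism algebra $A_J^\dagger$.

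Now let $J\subseteq J'$, and let $\pi_JM$ denote the largest quotient of $M\in\cN_{J'}$ lying in $\cN_J$. The Verma flag of $Q_{J'}(\la)$ can be arranged with the sections $M(\nu^\dagger)$ for $\nu\in\La_{J'}\setminus\Gamma_J$ at the bottom, and $\pi_J$ removes exactly these. So $\pi_JQ_{J'}(\la)$ is a projective cover of $L(\la^\dagger)$ in $\cN_J$ if $\la\in\Gamma_J$, and is zero otherwise. Moreover, with $\Sigma:=\Gamma_J\cap\La_{J'}$, we have
\begin{equation}\label{lieside}
A_{J'}^\dagger/\langle\La_{J'}\setminus\Gamma_J\rangle\cong\operatorname{End}\Big(\bigoplus_{\la\in\Sigma}\pi_JQ_{J'}(\la)\Big).
\end{equation}

\subsection{Proof of Theorem~\ref{main1}}
Put $Y^J:=Y/\langle\La\setminus\Gamma_J\rangle$. By Lemma~\ref{sub} we may identify $Y_J$ with the corner $1_{\La_J}Y^J1_{\La_J}$. For $J\subseteq J'$ and $\Sigma=\Gamma_J\cap\La_{J'}$, we claim that
\begin{equation}\label{yside}
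Y_{J'}/\langle\La_{J'}\setminus\Gamma_J\rangle=1_\Sigma Y^J1_\Sigma .
\end{equation}
Both sides have the form $1_\Sigma(Y/\langle X\rangle)1_\Sigma$. On the left $X=(\La\setminus\Gamma_{J'})\cup(\La_{J'}\setminus\Gamma_J)$, and on the right $X=\La\setminus\Gamma_J$. The first set is contained in the second. The first contains $\Sigma^\downarrow\setminus\Sigma$, as $\La_{J'}$ is an ideal of $\Gamma_{J'}$. The second is disjoint from $\Sigma^\uparrow$, as $\Gamma_J$ is a coideal. So the claim follows from Lemma~\ref{sub}.

Choose admissible intervals $J_1\subset J_2\subset\cdots$ with union $\Z$, and write $t$ for $J_t$ in all indices. Fix isomorphisms $\pi_tQ_{t+1}(\la)\cong Q_t(\la)$ for $\la\in\La_t$. By \eqref{lieside}, $A_t^\dagger$ becomes the quotient of $1_{\La_t}A_{t+1}^\dagger1_{\La_t}$ by its intersection with $\langle\La_{t+1}\setminus\Gamma_t\rangle$. By \eqref{yside}, $Y_t$ is obtained from $Y_{t+1}$ in exactly the same way. So Theorem~\ref{finite} and Lemma~\ref{glue} give compatible isomorphisms $Y_t\cong A_t^\dagger$.

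For $\la\in\Gamma_t$, put $Q_t(\la):=\pi_tQ_u(\la)$ for any $u\ge t$ with $\la\in\La_u$. Our fixed isomorphisms make this independent of $u$. Comparing \eqref{lieside} and \eqref{yside} and taking the union over $u$, we get
\[
Y^t\cong\bigoplus_{\la,\mu\in\Gamma_t}\Hom(Q_t(\mu),Q_t(\la)).
\]
Under these isomorphisms the map $Y^{t+1}\to Y^t$ is induced by $\pi_t$.

Every non-zero object of $\cN_t$ has an irreducible subquotient. So the $Q_t(\la)$ are finitely generated projective generators of $\cN_t$, and
\[
M\mapsto\bigoplus_{\la\in\Gamma_t}\Hom(Q_t(\la),M)
\]
is an equivalence from $\cN_t$ to the category of all $Y^t$-modules. These equivalences are compatible as $t$ grows. The summand indexed by $\la$ has dimension $[M:L(\la^\dagger)]$, and only finitely many $\la^\dagger$ with $\la\in\Gamma_t$ lie above a given weight. Thus finite dimensional weight spaces correspond to local finite dimensionality. Taking the union over $t$ gives the required equivalence.

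The assertion about $L(\la^\dagger)$ is clear. For $\la\in\La_t$, the module $Q_t(\la)$ corresponds to $1_\la Y^t$. It has a flag with top section $M(\la^\dagger)$ and other sections $M(\nu^\dagger)$ with $\nu<\la$. So $M(\la^\dagger)$ is its largest quotient involving only $L(\mu^\dagger)$ with $\mu\ge\la$. This completes the proof.

\section{Tensor product algebras of infinite level}\label{s4}

Since $Y$ does not depend on the shuffle, we assume in this section that $(c_1,\dots,c_l)=(0^{l-k},1^k)$. Then $\la^j=\{1,\dots,k\}$ for almost all $j$. Let $\alpha_1,\dots,\alpha_{l-1}$ be the simple roots of $\fsl_l$.

\subsection{Generators and relations}
Let $J\subseteq\Z$ be any interval. A {\em $J$-word} is made from a row of red letters, one for each $j\in J$ in increasing order, by inserting finitely many black letters. These go between consecutive red letters, or at an end of the row if it has one. The $j$th red letter has label $k_j$, and black letters have labels in $\{1,\dots,l-1\}$.

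A black letter between the red letters $p$ and $p+1$ has {\em position} $p$, and similarly at the ends. The {\em content} of a word is the sum of $\alpha_i$ over its black letters $i$. For $J\subseteq J'$, we regard $J$-words as $J'$-words by adding red letters on the outside.

A {\em diagram} joins two words by labelled, coloured strands. It has finitely many crossings, none of them between two red strands, and finitely many dots on black strands. Diagrams are multiplied by stacking, and the identity diagram of a word $x$ is denoted $1_x$. For two strands with labels $a$ and $b$, not both red, put
\[
Q_{ab}(u,v):=\begin{cases}
0&\text{if both are black and }a=b,\\
(b-a)(u-v)&\text{if both are black and }|a-b|=1,\\
u&\text{if the second is red and }a=b,\\
v&\text{if the first is red and }a=b,\\
1&\text{otherwise.}
\end{cases}
\]

\begin{Definition}\rm\label{tdef}
The algebra $\tT_J$ is spanned by diagrams, subject to the commutation of distant generators and of dots, and to the following local relations. Here $\xi_s$ is a dot on the $s$th strand involved, and $\tau_s$ crosses the $s$th and $(s+1)$th.
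\begin{itemize}
\item[(T1)] On two black strands with equal labels, $\tau_1\xi_2-\xi_1\tau_1=\xi_2\tau_1-\tau_1\xi_1=1$. Dots slide through all other crossings.
\item[(T2)] On strands $a,b$, we have $\tau_1^2=Q_{ab}(\xi_1,\xi_2)$.
\item[(T3)] On strands $a,b,a'$, at most one of them red, $\tau_2\tau_1\tau_2-\tau_1\tau_2\tau_1$ is zero unless the outer strands are black and $a=a'$. In that case it equals $\big(Q_{ab}(\xi_3,\xi_2)-Q_{ab}(\xi_1,\xi_2)\big)/(\xi_3-\xi_1)$.
\end{itemize}
Dots have degree $2$, and a crossing of equally labelled black strands has degree $-2$. Any other crossing has the degree, $0$ or $1$, of the polynomial $Q_{ab}$.

A word is {\em violating} if its leftmost black letter has no red letter of the same label to its left. Let $T_J$ be the quotient of $\tT_J$ by the ideal generated by the $1_x$ for violating $x$. Let $T_J(\beta)$ be its summand of content $\beta$.
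\end{Definition}

Reflection in a horizontal axis is an antiautomorphism of these algebras. A crossing of a red and a black strand with different labels is invertible. So for finite $J$ it is equivalent to kill the words beginning with a black letter, and $T_J$ is the tensor product algebra of \cite{W}, with the signs of \cite[\S2.3]{BLW}. If $J$ is unbounded below, a word whose leftmost black letter is $k$ is never violating.

We use two results from \cite[Chapters 4--5]{W}. For the formulation of the second, see \cite[Theorem 3.12]{LW} and \cite[\S5.6]{BLW}.

\begin{itemize}
\item[(W1)] For each label-preserving bijection between the black letters of $x$ and $y$, choose a diagram without dots realizing it in which no two strands cross twice. These diagrams, times monomials in the dots, form a basis of $1_y\tT_J1_x$. This extends to infinite $J$, as every diagram and relation involves only finitely many red strands.
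\item[(W2)] For finite $J$, the finite dimensional graded $T_J$-modules form a $U_q\fsl_l$-tensor product categorification of $\bigotimes_{j\in J}\bigwedge^{k_j}V$ in the sense of \cite[Definition 5.9]{BLW}, where $V$ is the natural module. The functor $F_i$ appends a black strand $i$, and its right adjoint is restriction, which induces $qe_ik_i$. To get the class $[x]$ of $1_xT_J$, read $x$ from the left, tensoring with the highest weight vector at each red letter and applying $f_i$ at each black letter $i$.
\end{itemize}
In (W2), $f_i,e_i,k_i$ are the generators of $U_q\fsl_l$, with coproduct $f_i\mapsto1\otimes f_i+f_i\otimes k_i$ and $e_i\mapsto k_i^{-1}\otimes e_i+e_i\otimes1$. By (W1), each $1_yT_J1_x$ is bounded below and has finite dimensional graded pieces.

For $\la\in\La$, choose a $\Z$-word $x(\la)$ as follows. After the $j$th red letter put black letters $i_1,\dots,i_t$ such that $f_{i_t}\cdots f_{i_1}$ takes the highest weight vector of $\bigwedge^{k_j}V$ to the basis vector indexed by $\la^j$. The content $\beta$ of $x(\la)$ is the same for all $\la\in\La$. We set
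\[
T:=T_\Z(\beta).
\]
Since $k_j=k+a_j-b_j$, the coefficient of $\alpha_k$ in $\beta$ is
\begin{equation}\label{atyp}
\sum_j\big(\min(k,k_j)-(k-b_j)\big)=\sum_j\min(a_j,b_j)=r.
\end{equation}

\subsection{Changing the interval}
Write $xi$ for the word obtained by appending a black letter $i$ to $x$. Write $y\setminus s$ for the word obtained by deleting a letter $s$ from $y$.

\begin{Lemma}\label{add}
Up to degree shifts, there are the following isomorphisms. They are compatible with right multiplication by $T_J$, and in (ii) also by the dot $\xi$ on the last strand.
\begin{itemize}
\item[(i)] Let $J$ have maximum $b$ and put $J':=J\cup\{b+1\}$. For a $J$-word $x$ and a $J'$-word $y$, we have $1_yT_{J'}1_x\cong1_{\bar y}T_J1_x$, where $\bar y$ is $y$ with its last red letter deleted.
\item[(ii)] Let $J=(-\infty,b]$. For $J$-words $x$ and $y$, we have
\[
1_yT_J1_{xk}\cong\bigoplus_s1_{y\setminus s}T_J1_x\otimes\C[\xi],
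\]
where $s$ runs over the black letters of $y$ labelled $k$.
\end{itemize}
\end{Lemma}

\begin{proof}
The maps from right to left append a strand, and then move its top end leftwards to its place in $y$. By (W1) they are isomorphisms for the algebras $\tT$.

It remains to check that the violating ideals correspond. Appending a letter to a violating word gives a violating word, which proves one inclusion. Conversely, consider an element of the left hand side that factors through a violating word $z$. Applying the isomorphism for $\tT$ with $z$ in place of $y$, we see that it comes from elements factoring through $\bar z$ in case (i), or through the words $z\setminus s$ in case (ii). The word $\bar z$ is clearly violating. In case (ii), the leftmost black letter of $z$ is not labelled $k$, so each $z\setminus s$ is violating too.
\end{proof}

\begin{Lemma}\label{approxT}
\begin{itemize}
\item[(i)] If $J'$ extends $J$ to the right and $\max J=b$, then $T_J$ is the corner of $T_{J'}$ given by the words with all positions $\le b$.
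\item[(ii)] If $J'$ extends $J$ to the left and $\min J=a$, then $T_J$ is the quotient of $T_{J'}$ by the words with some position $<a$.
\item[(iii)] Given $(-\infty,b]$-words $x,y$ and $d\in\Z$, the map $1_yT_{(-\infty,b]}1_x\to1_yT_{[a,b]}1_x$ is bijective in degrees $\le d$ for all $a\ll0$.
\end{itemize}
\end{Lemma}

\begin{proof}
Part (i) follows by iterating Lemma~\ref{add}(i), and part (ii) is immediate from the presentations.

For (iii), assume that $k_j=k$ for all $j<a$. The kernel is spanned by products through non-violating words $z$ whose leftmost black letter has position $<a$. That letter must be labelled $k$. Let $h$ be the number of black letters of $x$. Let $N$ be the number of red letters $j\ge a$ of label $k$ lying to the left of all black letters of $x$ and $y$. A basis diagram from $z$ to $x$ or $y$ has at least $N$ red-black crossings of degree one, and at most $\binom h2$ black crossings. So the kernel lies in degrees $\ge2N-2h(h-1)$. This tends to infinity as $a\to-\infty$.
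\end{proof}

Thus, for words $x,y$ with positions in a finite interval $J$, we have a surjection $1_yT_\Z1_x\to1_yT_J1_x$. It is bijective in any given range of degrees $\le d$ once $J$ is large.

\subsection{The Morita equivalence}
Let $J$ be admissible. The monomials of $\bigotimes_{j\in J}\bigwedge^{k_j}V$ of content $\beta$ are the vectors $v_\la$, $\la\in\La_J$, with $j$th factor indexed by $\la^j$. By (W2), $T_J(\beta)$ has graded irreducible modules $D_J(\la)$. The class of the projective cover of $D_J(\la)$ is $v_\la$ plus a combination of the $v_\nu$ with $\nu<\la$; recall that the quarter turn reverses the order. Let $T_J^\circ$ be the graded endomorphism algebra of the sum of these projectives.

By \cite[Theorems 2.12 and 3.10]{BLW} and Theorem~\ref{finite}, we have $T_J^\circ\cong A_J^\dagger\cong Y_J$, preserving labels. Both $Y_J$ and $T_J^\circ$ are Koszul, the latter by \cite[Theorem 5.26]{BLW}. So each is the associated graded algebra of its radical filtration. Hence
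\begin{equation}\label{gradediso}
T_J^\circ\cong Y_J\quad\text{as graded algebras with labelled idempotents.}
\end{equation}

We need to compare the labels for different $J$. For words of content $\beta$, write $x\le y$ if for all $p$ and $i$ the word $x$ has at least as many black letters $i$ in positions $\le p$ as $y$ does. Then $\nu\le\la$ if and only if $x(\nu)\le x(\la)$. By the coproduct formula, $[y]$ involves only the $v_\nu$ with $x(\nu)\le y$, and $v_\la$ has coefficient $1$ in $[x(\la)]$. Decomposing $1_yT_J$ into indecomposables, we deduce that
\begin{equation}\label{labels}
D_J(\nu)1_y\ne0\ \Rightarrow\ x(\nu)\le y,\qquad\quad D_J(\la)1_{x(\la)}=\C\ \text{ in degree }0 .
\end{equation}

\begin{Lemma}\label{char}
The character $\chi_\la:1_{x(\la)}T1_{x(\la)}\to\C$ given by the action on $D_J(\la)1_{x(\la)}$ is the same for all admissible $J$ with $\la\in\La_J$.
\end{Lemma}

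\begin{proof}
Let $J\subseteq J'$. By Lemma~\ref{approxT}, $T_J$ is a quotient of the corner of $T_{J'}$ given by the words with positions $\le\max J$. So $D_J(\la)$ is the truncation to this corner of some $D_{J'}(\nu)$, up to a shift. As $D_{J'}(\nu)1_{x(\la)}\ne0$, we have $x(\nu)\le x(\la)$. Therefore $x(\nu)$ belongs to the corner, and $D_J(\la)1_{x(\nu)}=D_{J'}(\nu)1_{x(\nu)}\ne0$. Now \eqref{labels} gives $x(\la)\le x(\nu)$, so $\nu=\la$.
\end{proof}

Write $1_{x(\la)}$ as a sum of primitive orthogonal idempotents in the degree zero part of $1_{x(\la)}T1_{x(\la)}$. Let $\varepsilon_\la$ be the one on which $\chi_\la$ equals $1$. Here is the precise form of Theorem~\ref{B}.

\begin{Theorem}\label{main2}
There is an isomorphism of graded algebras
\[
Y\cong T^\circ:=\bigoplus_{\la,\mu\in\La}\varepsilon_\la T\varepsilon_\mu,\qquad1_\la\mapsto\varepsilon_\la .
\]
Every $1_xT$ is a finite direct sum of shifts of the modules $\varepsilon_\la T$.
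\end{Theorem}

\begin{proof}
Let $J$ be admissible and $\la\in\La_J$. The image of $\varepsilon_\la$ in $T_J$ acts non-trivially on $D_J(\la)$ by Lemma~\ref{char}. It is primitive, since a non-zero quotient of a local ring is local. By \eqref{labels} it generates the projective cover of $D_J(\la)$, with no shift.

Now fix a finite set $\Sigma\subset\La$ and $d\in\N$. For large $J$, Lemma~\ref{approxT} shows that $1_\Sigma T^\circ1_\Sigma\to1_\Sigma T_J^\circ1_\Sigma$ is bijective in degrees $\le d$. In particular $T^\circ$ is non-negatively graded. Using \eqref{gradediso} and Corollary~\ref{approxY}, we get a graded, label-preserving isomorphism
\[
1_\Sigma Y1_\Sigma\big/(\text{degrees}>d)\ \cong\ 1_\Sigma T^\circ1_\Sigma\big/(\text{degrees}>d).
\]
Let $\Sigma$ and $d$ increase along an exhaustive sequence. By Lemma~\ref{glue} these isomorphisms can be chosen compatibly. They then assemble to an isomorphism $Y\cong T^\circ$.

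For the last assertion, let $\varepsilon$ be a primitive idempotent of degree zero in $1_xT1_x$. Choose an admissible $J$ in which it has non-zero image. Then $\varepsilon T_J$ is a shift of $\varepsilon_\la T_J$ for some $\la\in\La_J$. Lift the isomorphism and its inverse to homogeneous elements $u\in\varepsilon T\varepsilon_\la$ and $v\in\varepsilon_\la T\varepsilon$. The products $uv$ and $vu$ lie in the local rings $(\varepsilon T\varepsilon)_0$ and $(\varepsilon_\la T\varepsilon_\la)_0$, and they are invertible in non-zero quotients of these rings. So they are invertible, and $\varepsilon T$ is a shift of $\varepsilon_\la T$.
\end{proof}

\begin{Remark}\rm
For $l=2$, the block $\B$ consists of finite dimensional supermodules, and $A$ is the arc algebra $K_r^\infty$ of \cite{BS}. Red strands labelled $0$ or $2$ can be erased up to Morita equivalence. So the Koszul dual of $K_r^\infty$ is given by $r$ black strands moving among a $\Z$-indexed family of red strands, all labelled $1$. For $r=1$, relation (T2) says that the two loops of length two at each position agree. This is the preprojective algebra mentioned in the introduction.
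\end{Remark}

\section{Structure of the Koszul dual}\label{s5}

We now use the presentation to prove Theorems~\ref{A}(ii) and \ref{C}.

\subsection{The derived equivalence}
We first need to know that finitely generated $Y$-modules form an Abelian category. The proof is a Gr\"obner argument in the manner of \cite{SS}.

\begin{Lemma}\label{noeth}
Submodules of finitely generated $Y$-modules are finitely generated.
\end{Lemma}

\begin{proof}
By Theorem~\ref{main2} it suffices to show that each $1_x\tT_\Z$ is Noetherian. Let $x$ have $h$ black letters, in positions $p_1^0\le\dots\le p_h^0$; we may assume that $h>0$. Let $S\subseteq\tT_\Z$ be spanned by the diagrams with no crossing of two black strands.

For $p=(p_1\le\dots\le p_h)$, let $\theta_p\in1_xS$ be the diagram with fewest crossings that moves the black strands to the positions $p$. It is unique up to commuting distant crossings. By (T1), (T2) and (W1), the monomials $\theta_p\xi^a$ with $a\in\N^h$ form a basis of $1_xS$.

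Declare that $(p,a)\sqsubseteq(p',a')$ if, for all $s$, we have $a_s\le a_s'$ and $p_s$ lies weakly between $p_s^0$ and $p_s'$. In that case $\theta_{p'}$ is $\theta_p$ times a diagram through which all dots slide. Fix a monomial order on the $\xi^a$. A submodule of $1_xS$ is the sum of its intersections with the spaces $\theta_p\C[\xi_1,\dots,\xi_h]$, and their leading monomials form an upper set for $\sqsubseteq$. Our poset is a finite union of subposets of $\N^{2h}$. So this upper set is finitely generated by Dickson's lemma, and $1_xS$ is a Noetherian $S$-module.

For any word $y$ of the same content as $x$, let $y^\flat$ be obtained by moving each black letter to the nearest position in $[p_1^0,p_h^0]$, keeping their order. By (W1), $1_x\tT_\Z1_y\subseteq1_x\tT_\Z1_{y^\flat}S$. There are finitely many words $y^\flat$, and each $1_x\tT_\Z1_{y^\flat}$ is finitely generated over the dots. Hence $1_x\tT_\Z$ is finitely generated over $S$. So it is Noetherian over $S$, and therefore over $\tT_\Z$.
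\end{proof}

Let $\grmod Y$ be the category of finitely generated graded $Y$-modules. In the next theorem the parities $c_i$ may again come in any order. We grade $L(\la)\subseteq\nabla(\la)\subseteq I(\la)$ with socle in degree zero.

\begin{Theorem}\label{derived}
The category $\grmod Y$ has global dimension $2\df(\B)$. There is a triangulated equivalence
\[
\mathbb K:D^b(\B^{\mathrm{gr}})\to D^b(\grmod Y)
\]
with $\mathbb K(M\langle1\rangle)\cong(\mathbb KM)\langle-1\rangle[-1]$ and $\mathbb KL(\la)\cong1_\la Y$. The objects $\mathbb KI(\la)$ and $\mathbb K\nabla(\la)$ are modules, and they correspond under Theorem~\ref{main1} to $L(\la^\dagger)$ and $M(\la^\dagger)$.
\end{Theorem}

\begin{proof}
The objects $L(\la)\langle d\rangle[d]$ generate $D^b(\B^{\mathrm{gr}})$. By Koszulity there are no morphisms of non-zero cohomological degree between them. So tilting theory \cite{K} gives an equivalence $\mathbb K$ onto the bounded homotopy category of finitely generated graded projective $Y$-modules. It sends $L(\la)\langle d\rangle[d]$ to $1_\la Y\langle-d\rangle$, and
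\begin{equation}\label{cohom}
\big(H^i(\mathbb KM)1_\mu\big)_d\cong\Ext^{i+d}_{\B^{\mathrm{gr}}}(L(\mu),M\langle d\rangle).
\end{equation}
If $M$ is a module, its grading filtration represents $\mathbb KM$ by a minimal complex. This complex has one summand $1_\mu Y\langle d\rangle$ in cohomological degree $-d$ for each composition factor $L(\mu)\langle-d\rangle$ of $M$.

By \eqref{cohom}, $\mathbb KI(\la)$ is the one dimensional module supported at $\la$. So the projective dimension of this module is the top degree of $P(\la)=1_\la A$. Now $1_\la A_J$ is a subquotient of $1_\la A$, and it equals $1_\la A$ for large $J$. The top degree of $A_J$ is the global dimension of its Koszul dual $Y_J$, which is $2\df(\B)$ by Theorem~\ref{finite}. Hence $2\df(\B)$ is the largest projective dimension of an irreducible graded $Y$-module.

The same holds for left modules, by the duality on $\B$. Computing $\operatorname{Tor}$ against these, we see that all minimal projective resolutions in $\grmod Y$ have length at most $2\df(\B)$. Their terms are finitely generated by Lemma~\ref{noeth}. So the homotopy category above is $D^b(\grmod Y)$.

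Finally, standard Koszulity and \eqref{cohom} show that $\mathbb K\nabla(\la)$ is a module supported on $\{\mu\mid\mu\ge\la\}$. Its minimal complex presents it as a quotient of $1_\la Y$ by images of modules $1_\nu Y\langle1\rangle$ with $\nu<\la$. So it is the largest quotient of $1_\la Y$ with that support, and Theorem~\ref{main1} applies.
\end{proof}

\subsection{Freeness}
Lemma~\ref{add} describes the effect of removing a red strand or a black strand labelled $k$. The next lemma treats the other labels.

\begin{Lemma}\label{proj}
Let $J=(-\infty,b]$, let $y$ be a $J$-word, and let $i\ne k$. The $T_J$-module $M:=\bigoplus_x1_yT_J1_{xi}$ is finitely generated and projective. For $a\ll0$, its base change to $T_{[a,b]}$ is $M_a:=\bigoplus_x1_yT_{[a,b]}1_{xi}$.
\end{Lemma}

\begin{proof}
For a finitely generated graded projective $T_J$-module $P$, write $P_a$ for its base change to $T_{[a,b]}$. By Lemma~\ref{approxT}(iii), the degree zero homomorphisms from $P$ to another such module, or to $M$, are unchanged by adding the subscript $a$ when $a\ll0$.

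By (W2), $M_a$ is projective with class $qe_ik_i[y]$. Commuting $e_i$ through the expression for $[y]$, we write this class as $\sum_sg_s[y\setminus s]$. Here $s$ runs over the black letters $i$ of $y$, and $g_s\in\Z[q,q^{-1}]$. The $g_s$ are independent of $a\ll0$, because the $k$th fundamental weight is orthogonal to $\alpha_i$. Separating their positive and negative coefficients, we obtain finitely generated projective $T_J$-modules $P^\pm$ with
\[
M_a\oplus P_a^-\cong P_a^+\qquad\text{for all }a\ll0 .
\]
By the first paragraph, $P^+\cong P\oplus P^-$ for some $P$. Then $P_a\cong M_a$ for all $a\ll0$, by the Krull--Schmidt theorem.

Let $X_a$ be the set of degree zero maps $P\to M$ inducing an isomorphism $P_a\to M_a$. For $a\ll0$ it is a single orbit of $\operatorname{Aut}(P)=\operatorname{Aut}(P_a)$. An element of $X_{a-1}$ induces a surjection $P_a\to M_a$, which is bijective by dimension. So $X_{a-1}\subseteq X_a$, and these orbits all coincide for $a\ll0$. Any of their elements is an isomorphism $P\to M$, by Lemma~\ref{approxT}(iii).
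\end{proof}

By \eqref{atyp}, the words of $T$ have exactly $r$ black letters labelled $k$. Let $z_a$ be the $a$th elementary symmetric polynomial in the dots on these strands. By (T1), it commutes with every diagram. So $Z:=\C[z_1,\dots,z_r]$ acts centrally on $T$, and hence on $Y$.

\begin{Theorem}\label{free}
Each $\Ext_\B^*(L(\mu),L(\la))$ is a free graded $Z$-module of finite rank. In particular,
\[
\prod_{a=1}^r(1-q^{2a})\cdot\sum_{d\ge0}q^d\dim\Ext^d_\B(L(\mu),L(\la))\ \in\ \N[q].
\]
\end{Theorem}

\begin{proof}
Let $R_x$ be the polynomial ring in the dots on the black letters of $x$ labelled $k$. We claim that $1_yT_J1_x$ is a free right $R_x$-module of finite rank, for all $J=(-\infty,b]$ and all $J$-words $x,y$. We argue by induction on the number of black letters of $x$, the case of none being trivial.

By Lemma~\ref{add}(i) we may delete red letters from the end of $x$, so we may assume that $x=x'i$. If $i=k$, then $R_x=R_{x'}\otimes\C[\xi]$, and the claim follows from Lemma~\ref{add}(ii) and induction. If $i\ne k$, then $R_x=R_{x'}$. By Lemma~\ref{proj}, $1_yT_J1_x$ is then an $R_{x'}$-summand of a finite sum of shifts of modules $1_{y'}T_J1_{x'}$. These are free by induction, and a finitely generated graded projective module over a polynomial ring is free. This proves the claim.

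For $x$ of content $\beta$, the ring $R_x$ is free of rank $r!$ over $Z$. So Lemma~\ref{approxT}(i) shows that every $1_yT1_x$ is free of finite rank over $Z$. The same follows for the summands $\varepsilon_\la T\varepsilon_\mu$. Now apply Theorem~\ref{main2}.
\end{proof}

\subsection{Categorical skew Howe duality}
Keep $l$, $k$ and the column sums fixed, with the parities ordered as in Section~\ref{s4}. Let $\cP_J$ be the category of finitely generated graded projective $T_J$-modules, of all contents. The summand $T_\Z(\gamma)$ is non-zero exactly when $\gamma$ is the content of a word $x(\la)$ for some matrix $\la$ with these column sums. In that case $\gamma$ determines $(n_1,\dots,n_l)$. So by Theorem~\ref{main2}, $\cP_\Z$ is the sum of the categories of graded projectives over the Koszul duals of all blocks with these column sums.

Recall from \cite[\S5.1]{R} that a $2$-representation is given by functors $F_i$ with specified right adjoints, together with a quiver Hecke algebra action on products of the $F_i$. Certain natural maps built from these data, which lift the commutation relations, are required to be invertible. The form of these maps for the node $i$ depends on the weight only through its pairing with $\alpha_i$. For $i\ne k$ this pairing makes sense on $\cP_\Z$, since only finitely many red strands are labelled $i$.

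\begin{Theorem}\label{howe}
Appending black strands with labels $i\ne k$ at the far right makes $\cP_\Z$ into an integrable graded $2$-representation of $\fsl_k\oplus\fsl_{l-k}$. There is no integrable $2$-representation of $\fsl_l$ on $\cP_\Z$ in which content $\gamma$ has weight $\varpi-\gamma$ for a fixed weight $\varpi$.
\end{Theorem}

\begin{proof}
First let $J=(-\infty,b]$. By Lemma~\ref{proj}, restriction is a right adjoint to $F_i$ on $\cP_J$. On any given objects, base change to $T_{[a,b]}$ commutes with these functors, the adjunctions, and the dots and crossings, provided that $a\ll0$. The maps required to be invertible become so after this base change, by (W2) and \cite[Theorem 5.30]{R}. So they are invertible by Lemma~\ref{approxT}(iii). The power of $f_i$ needed to kill $[x]$ is bounded independently of $a$, so the action is integrable.

Now take $b$ so large that $k_j=k$ for $j>b$. Strands with labels $i\ne k$ pass freely through the red strand $b+1$. Hence the $F_i$, with their dots and crossings, commute with the full embedding $\cP_{(-\infty,b]}\subseteq\cP_{(-\infty,b+1]}$.

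The right adjoints are compatible too. For a $(-\infty,b+1]$-word $y$, let $\theta$ be the morphism from the projective of $y$ to a shift of that of $\bar y$ which moves the last red strand to the end. By the reflection of Lemma~\ref{add}(i), $\Hom(\theta,P)$ is bijective for all $P\in\cP_{(-\infty,b]}$. So is $\Hom(F_i\theta,P)$, since $F_i\theta$ is the corresponding morphism for $yi$. Thus the object representing $\Hom(F_i-,P)$ on the smaller category also represents it on the larger one. Passing to the union over $b$ proves the first assertion.

For the second, $T_\Z(t\alpha_k)$ is non-zero for all $t\ge0$ by Lemma~\ref{add}, and there are no words of content $t\alpha_k$ with $t<0$. So the set of weights would not be stable under the reflection in $\alpha_k$.
\end{proof}

\begin{thebibliography}{CMW}

\bibitem[ADL]{ADL} I. \'Agoston, V. Dlab and E. Luk\'acs, Quasi-hereditary extension algebras, {\em Algebr. Represent. Theory} {\bf 6} (2003), 97--117.

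\bibitem[Ba]{Ba} E. Backelin, Koszul duality for parabolic and singular category $\cO$, {\em Represent. Theory} {\bf 3} (1999), 139--152.

\bibitem[BGS]{BGS} A. Beilinson, V. Ginzburg and W. Soergel, Koszul duality patterns in representation theory, {\em J. Amer. Math. Soc.} {\bf 9} (1996), 473--527.

\bibitem[BLW]{BLW} J. Brundan, I. Losev and B. Webster, Tensor product categorifications and the super Kazhdan-Lusztig conjecture, {\em Int. Math. Res. Not.} (2017), 6329--6410; arXiv:1310.0349.

\bibitem[BS]{BS} J. Brundan and C. Stroppel, Highest weight categories arising from Khovanov's diagram algebra IV: the general linear supergroup, {\em J. Eur. Math. Soc.} {\bf 14} (2012), 373--419.

\bibitem[CMW]{CMW} S.-J. Cheng, V. Mazorchuk and W. Wang, Equivalence of blocks for the general linear Lie superalgebra, {\em Lett. Math. Phys.} {\bf 103} (2013), 1313--1327.

\bibitem[CM]{CM} K. Coulembier and V. Mazorchuk, Some homological properties of category $\cO$, IV, {\em Forum Math.} {\bf 29} (2017), 1083--1124; arXiv:1509.04391.

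\bibitem[CP]{CP} K. Coulembier and I. Penkov, On an infinite limit of BGG categories $\cO$, {\em Mosc. Math. J.} {\bf 19} (2019), 655--693.

\bibitem[CS]{CS} K. Coulembier and V. Serganova, Homological invariants in category $\cO$ for the general linear superalgebra, {\em Trans. Amer. Math. Soc.} {\bf 369} (2017), 7961--7997.

\bibitem[H]{H} S. Hirota, A proof of the Jung--Kim conjecture on the centers of walled Brauer algebras, arXiv:2610.21576.

\bibitem[K]{K} B. Keller, Deriving DG categories, {\em Ann. Sci. \'Ecole Norm. Sup.} {\bf 27} (1994), 63--102.

\bibitem[LNV]{LNV} A. Lacabanne, G. Naisse and P. Vaz, Tensor product categorifications, Verma modules and the blob 2-category, arXiv:2005.06257.

\bibitem[LNW]{LNW} C.-J. Lai, D. Nakano and A. Wilbert, Category $\cO$ for Lie superalgebras, arXiv:2505.17563.

\bibitem[LW]{LW} I. Losev and B. Webster, On uniqueness of tensor products of irreducible categorifications, {\em Selecta Math.} {\bf 21} (2015), 345--377.

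\bibitem[MOS]{MOS} V. Mazorchuk, S. Ovsienko and C. Stroppel, Quadratic duals, Koszul dual functors, and applications, {\em Trans. Amer. Math. Soc.} {\bf 361} (2009), 1129--1172.

\bibitem[NV]{NV} G. Naisse and P. Vaz, 2-Verma modules, arXiv:1710.06293.

\bibitem[R]{R} R. Rouquier, 2-Kac-Moody algebras, arXiv:0812.5023.

\bibitem[SS]{SS} S. Sam and A. Snowden, Gr\"obner methods for representations of combinatorial categories, {\em J. Amer. Math. Soc.} {\bf 30} (2017), 159--203.

\bibitem[W]{W} B. Webster, Knot invariants and higher representation theory, {\em Mem. Amer. Math. Soc.} {\bf 250} (2017), no.~1191.

\bibitem[Z]{Z} Y. Zhao, Categorical complexity of Verma and simple modules in the distinguished category $\cO$ for $\gl(m|n)$, arXiv:2612.11505.

\end{thebibliography}

\end{document}
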